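# Semi-global solvability under condition (Ψ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a principal type pseudodifferential operator satisfying condition (Ψ) is solvable near every non-trapping compact set. The cokernel is finite dimensional and smooth, at most 3/2 derivatives are lost, and smooth data give smooth solutions. Together with Hörmander's necessity theorem, this gives the semi-global form of the Nirenberg–Treves conjecture. Semi-global solvability was known under the stronger condition (P), whereas the theorems of Dencker and Lerner under (Ψ) concern small neighborhoods of a point.

**Contents.** 1. Introduction and statement of the results. 2. The geometry of condition (Ψ). 3. Energy estimates. 4. From semi-classical to semi-global estimates. A. Appendix.

## 1. Introduction and statement of the results

### 1.1. Introduction

Lewy's example [Lw] of 1957 showed that an equation with simple characteristics may have no solution. In 1970, Nirenberg and Treves [NT] conjectured that the solvability of a principal type operator is decided by a sign condition on its principal symbol, condition (Ψ). The question has a local form, where one solves near a point, and a semi-global form, where one solves near a prescribed compact set.

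For real principal symbols, the semi-global problem was solved by Duistermaat and Hörmander [DH] under a non-trapping hypothesis. Under condition (P), to which (Ψ) reduces for differential operators, Beals and Fefferman [BF] proved local solvability. Hörmander [H1] then proved in 1978 the semi-global theorem under (P), and with it the existence of smooth solutions; see also [D1]. Following an idea of Moyer, he also showed that (Ψ) is necessary for solvability at any compact set [H2, Theorem 26.4.7].

The sufficiency of (Ψ) came later, and only in the local form. Lerner proved it in two dimensions [L1] and showed that the loss can exceed one derivative in higher dimensions [L2]. Dencker [D2] proved it in all dimensions, and Lerner [L4] reduced the loss to 3/2 derivatives. The neighborhood in these last two theorems is small and depends on the Sobolev index. To our knowledge the semi-global problem has remained open. We solve it here.

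Two things restrict the method of [D2] and [L4] to short pieces of bicharacteristics. First, the errors are absorbed by a rapidly increasing correction to the multiplier. This correction creates a new error, quadratic in its size, so one meets a Riccati inequality. Second, microlocal cutoffs produce errors as large as the quantity being estimated, unless the time interval is small.

We keep three ideas from these works: Dencker's use of the signed distance to the sign changes, Lerner's use of the Wick quantization [L3], and a quadratic term in the multiplier, as in [L4]. The new steps are the following.

1. We correct the signed distance by shrinking the balls on which the symbol has a constant sign. When the symbol is nearly quadratic, this amounts to adding a constant to it. Such a constant is produced by conjugation with a function of time, so the Riccati term disappears (Section 2).
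2. We prove the lower bound for the product of the symbol and the multiplier by comparing them on each coherent state. This argument allows a large Carleman weight (Section 3).
3. We deduce a maximum principle for the supports of defect measures, which replaces the smallness of the time interval in the localization (Section 4). It plays the part of the superharmonicity of the regularity function in [H1].

The local solvability theorems are not used in the proof.

### 1.2. Statement of the result

Let $\mathcal M$ be a smooth manifold of dimension $n+1\ge2$ with a positive density. Let $P$ be a properly supported polyhomogeneous pseudodifferential operator of order $m$ on $\mathcal M$, with principal symbol $p$. The zeros of $p$ in $T^*\mathcal M\setminus0$ are the characteristic points.

**Definition 1.2.1.** A *semi-bicharacteristic* is an integral curve of $H_{\operatorname{Re}zp}$ on which $\operatorname{Re}zp=0$, where $z$ is a smooth complex function without zeros near the curve.

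*Condition* (Ψ) holds in an open subset of $\mathcal M$ if $\operatorname{Im}zp$ never changes sign from $-$ to $+$ along such an oriented curve lying over that subset.

A compact set $K\subset\mathcal M$ is *non-trapping* if every characteristic point over $K$ lies on a compact semi-bicharacteristic interval, neither end point of which is a characteristic point over $K$.

One gets the same condition (Ψ) by using only homogeneous $z$ [H2, Theorem 26.4.12]. The non-trapping condition is the one used under (P) in [H2, Section 26.11]. It implies that $dp\ne0$ at the characteristic points over $K$.

**Theorem 1.2.2.** *Let $K$ be a non-trapping compact set, and assume that* (Ψ) *holds in a neighborhood of $K$.*

(i) *If $v\in\mathcal E'(K)$ and $P^*v\in H^s$, then $v\in H^{s+m-3/2}$, and for every $M$*
$$\|v\|_{s+m-3/2}\le C_{s,M}\big(\|P^*v\|_s+\|v\|_{-M}\big).\tag{1.2.1}$$
*The space $N(K)=\{v\in\mathcal E'(K):P^*v=0\}$ is a finite dimensional subspace of $C_c^\infty(\mathcal M)$.*

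(ii) *There is a neighborhood $V$ of $K$ with the following property. For every real $s$ and every $f\in H^s_{\rm loc}(\mathcal M)$ orthogonal to $N(K)$, there is $u\in H^{s+m-3/2}_{\rm loc}(\mathcal M)$ with $Pu=f$ in $V$. If $f$ is smooth, $u$ can be chosen smooth.*

One says that $P$ is solvable at $K$ if $Pu=f$ has a distribution solution near $K$ for all $f$ in a subspace of finite codimension of $C^\infty(\mathcal M)$. By [H2, Theorem 26.4.7], this forces (Ψ) to hold near $K$. We therefore obtain:

**Corollary 1.2.3.** *$P$ is solvable at a non-trapping compact set $K$ if and only if* (Ψ) *holds in a neighborhood of $K$.*

**Remark 1.2.4.** If $\partial_\xi p\neq0$ at the characteristic points over $x_0$, then $K=\{x_0\}$ is non-trapping and $N(K)=0$. We recover the theorem of [L4], now with a neighborhood independent of $s$ and with smooth solutions.

Some hypothesis on trapping is needed, as a constant vector field with Liouville slope on the two-torus shows. We do not claim that 3/2 is optimal. By [L2] it cannot be replaced by 1.

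### 1.3. Some notations

Points of $\mathbb R^{2n}$ are written $X,Y,Z$. Primes and the Laplacian $\Delta$ refer to these variables, $|\cdot|$ is the Euclidean or operator norm, and $\langle s\rangle=(1+|s|^2)^{1/2}$. For a symmetric matrix $Q$, we let $\lambda^+(Q)$ be the maximum of $0$ and its eigenvalues, and $\lambda^-(Q)=\lambda^+(-Q)$. The Hamilton field is $H_f=\partial_\xi f\cdot\partial_x-\partial_xf\cdot\partial_\xi$. In Sections 2 and 3 the letter $m$ denotes the multiplier.

We use the standard semi-classical calculus, Fourier integral operators and defect measures, as in [Z]. We also use the following result.

**Bony's theorem** [B]. *Let $S$ be a closed subset of an open set of $\mathbb R^N$. Call $\zeta$ an exterior normal at $y\in S$ if it is normal at $y$ to an open ball which is disjoint from $S$ and has $y$ on its boundary. If a smooth vector field is orthogonal to all exterior normals, then its integral curves which meet $S$ are contained in $S$.*

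## 2. The geometry of condition (Ψ)

### 2.1. The basic structure

Let $I=[-T,T]$, where $T>0$ is *arbitrary*. Let $q(t,X)$ be real and smooth on $I\times\mathbb R^{2n}$, with compact support in $X$, and assume
$$s<t,\quad q(s,X)>0\ \Longrightarrow\ q(t,X)\ge0.\tag{2.1.1}$$
For small $\varepsilon>0$ we put
$$k(t,Y)=\varepsilon^{-2}q(t,\varepsilon Y),\qquad\text{so that}\quad |k^{(j)}|\le C_j\varepsilon^{j-2}.$$
A constant is *fixed* if it depends only on $q$ and $T$. Other dependences are shown by subscripts or stated. The parameter $\varepsilon$ is always small with respect to all other parameters.

Let $\Omega(t)=\bigcup_{s\le t}\{k(s,\cdot)>0\}$. By (2.1.1), this open set lies between $\{k(t,\cdot)>0\}$ and $\{k(t,\cdot)\ge0\}$. Define
$$\delta(t,Y)=\min\big(\operatorname{dist}(Y,\Omega(t)^c),\varepsilon^{-1}\big)-\min\big(\operatorname{dist}(Y,\Omega(t)),\varepsilon^{-1}\big).$$
We use only the following immediate properties of $\delta$.

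* (D1) $\delta$ is nondecreasing in $t$, 1-Lipschitz in $Y$, and $|\delta|\le1/\varepsilon$.
* (D2) If $\pm\delta(t,Y)=r\ge0$, then $\pm k\ge0$ on $\bar B(Y,r)$. If also $r<1/\varepsilon$, then $k$ has a zero at distance $r$ from $Y$.
* (D3) If $\pm k>0$ on $B(Y,r)$ and $0<r\le1/\varepsilon$, then $\pm\delta(t,Y)\ge r$.

These properties and (2.1.1) are preserved by the *time reversal* $(t,q,\delta)\mapsto(-t,-q,-\delta)$.

For a function $m$ we set
$$\mathcal H_m=|k''|+(\varepsilon|k'|)^{1/2}+\varepsilon\langle m\rangle,\qquad R=\frac{|k''|^2}{|k'|+|k''|+\varepsilon}.$$

**Definition 2.1.1.** Let $t\in I$, $g\in\mathbb R$ and $L\ge1$. A 2-Lipschitz function $m$ on $\mathbb R^{2n}$ with $|m|\le3/\varepsilon$ is *$L$-adapted to $k+g$* on a set if, on that set,
$$\big|k+g-|k'|\,m\big|\le L\,\mathcal H_m\langle m\rangle^2,\tag{2.1.2}$$
$$\pm m\ge L\ \Longrightarrow\ \pm(k+g)\ge-|k''|.\tag{2.1.3}$$

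We shall see in Section 3 that an $L$-adapted multiplier produces an error $D(L)R$, located where $|m|\le D(L)$, for a certain function $D$. The main result of this section says that such an error can be absorbed on the whole of $I$.

**Theorem 2.1.2.** *Let $D:[1,\infty)\to[1,\infty)$ be any function. There exist a ball $U$ centered at $0$, a constant $C_D$, a bounded measurable function $g(t)$, and a measurable function $L(t)$ taking at most two values, all independent of $\varepsilon$, with the following property. For small $\varepsilon$ there is a function $m(t,Y)$, nondecreasing in $t$, such that $m(t,\cdot)$ is $L(t)$-adapted to $k+g(t)$ on $U/\varepsilon$, and*
$$\partial_tm\ \ge\ D(L)\,R\,\mathbf 1_{\{|m|\le D(L)\}}+\frac{\varepsilon m^2}{25T}-C_D\,\varepsilon\qquad\text{a.e. in }I\times U/\varepsilon.\tag{2.1.4}$$

### 2.2. Some lemmas on balls

**Lemma 2.2.1.** *Assume that $k\le0$ and $k''(e,e)\ge\lambda\ge0$ on $\bar B(Z,r)$, for some unit vector $e$. Then*
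$$k(Y_1)\le-\tfrac\lambda2\big(r^2-|Y_1-Z|^2\big)\quad\text{for }Y_1\in\bar B(Z,r).$$
*If the ball is at distance at most $d$ from $Y$ and $0\le s\le r$, there is a point $Y_1$ with $|Y_1-Y|\le d+s$ and $k(Y_1)\le-\lambda rs/2$.*

*Proof.* The function $k+\frac\lambda2(r^2-|\cdot-Z|^2)$ is convex on the chords parallel to $e$ and nonpositive at their ends. For the second assertion, take the point of $\bar B(Z,r-s)$ nearest to $Y$. ∎

Note also that a ball at distance at most $d$ from $Y$ contains balls of every smaller radius with the same property.

Let $\kappa\ge1$ be a parameter, and put $A^\pm(t)=1+\kappa(T\pm t)$ and $A=1+2\kappa T$. For $b\geq1$ and $r\in\mathbb R$, define $\sigma_b(r)$ by
$$\sigma_b|\sigma_b|=r|r|-2b.$$
It is continuous, increasing in $r$ and decreasing in $b$, and $r-2\sqrt b\le\sigma_b(r)\le r$. We set
$$m^+(t,Y)=\min_Z\big[\,|Y-Z|-\sigma_{A^+(t)}(-\delta(t,Z))\big],\qquad m^-(t,Y)=\max_Z\big[\sigma_{A^-(t)}(\delta(t,Z))-|Y-Z|\,\big].$$
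Time reversal exchanges $m^+$ and $-m^-$, so it suffices to discuss $m^+$.

Given $(t,Y)$, choose a minimizer $Z$, and put $r^+=-\delta(t,Z)$ and $\sigma^+=\sigma_{A^+(t)}(r^+)$. Define $\sigma^-$ in the same way from a maximizer for $m^-$. Since $m^+=|Y-Z|-\sigma^+$, we have:

* (B1) If $\sigma^+<0$, then $|\sigma^+|\le m^+$. If $\sigma^+\ge0$, then $r^+\ge\langle\sigma^+\rangle$.
* (B2) If $r^+>0$, then $k\le0$ on $\bar B(Z,r^+)$, and this ball is at distance at most $\max(m^+,0)$ from $Y$.

**Lemma 2.2.2.** *The functions $m^\pm$ are 1-Lipschitz in $Y$ and nondecreasing in $t$, and*
$$\delta-2\sqrt A\le m^-\le\delta\le m^+\le\delta+2\sqrt A.$$
*For each $Y$ and almost every $t$, we have $\partial_tm^\pm\ge\kappa/\langle\sigma^\pm\rangle$.*

*Proof.* The first assertions follow from (D1) and the properties of $\sigma_b$. For $s<t$, using at time $s$ the minimizer chosen at time $t$, we get
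$$m^+(t,Y)-m^+(s,Y)\ge\sigma_{A^+(s)}(r^+)-\sigma_{A^+(t)}(r^+).$$
It remains to note that $\partial_b\sigma_b=-1/|\sigma_b|$. ∎

**Lemma 2.2.3.** *Let $\lambda>0$ and $\rho=2|k'(Y)|/\lambda+(2|k(Y)|/\lambda)^{1/2}$. Assume that $\rho\le1/\varepsilon$ and $k''\le\lambda\operatorname{Id}$ on $B(Y,\rho)$. Then, at $Y$,*
$$k+A^+\lambda\ge|k'|m^+-\tfrac\lambda2(m^+)^2,\qquad\text{and}\qquad m^+\ge0\Rightarrow k+A^+\lambda\ge0.$$

*Proof.* Put $x=|k'|/\lambda$ and $y=k/\lambda+A^+$. Both claims are clear if $2y\ge x^2$.

Otherwise let $r^2=x^2-2y+2A^+$ and $Z_1=Y-k'/\lambda$. The ball $B(Z_1,r)$ lies in $B(Y,\rho)$, and on it Taylor's formula gives $k\le\frac\lambda2(|\cdot-Z_1|^2-r^2)<0$. By (D3), $-\delta(Z_1)\ge r$. Hence $m^+\le x-(x^2-2y)^{1/2}$, which gives both claims. ∎

### 2.3. Inequalities valid at all times

**Lemma 2.3.1.** *If $m^-\le m\le m^+$, then*
$$\big|k-|k'|m\big|+|k'|(m^+-m^-)\le C_\kappa\mathcal H_m\langle m\rangle^2.$$

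*Proof.* Since $|m-\delta|\le2\sqrt A$, we may use $\mathcal H\langle\delta\rangle^2$ on the right, where $\mathcal H=\mathcal H_\delta\le C$. We first show that
$$\big|k-|k'|\delta\big|\le C\mathcal H\langle\delta\rangle^2.\tag{2.3.1}$$
This is clear if $|\delta|=1/\varepsilon$, for then $\mathcal H\ge1$. If $0\le\delta<1/\varepsilon$, the minimum of $k$ on $\bar B(Y,\delta)$ is $0$ by (D2), and it is $k-|k'|\delta+O(\mathcal H\delta^2)$ by Taylor's formula. Negative $\delta$ is treated in the same way.

We have $|k'|\le\mathcal H^2/\varepsilon$ and $\langle\delta\rangle\le\mathcal H/\varepsilon$, so (2.3.1) gives $|k|\le C\mathcal H^3/\varepsilon^2$. With $\lambda=C_2\mathcal H$, $C_2\ge1$, the radius in Lemma 2.2.3 is at most $CC_2^{-1/2}\mathcal H/\varepsilon$. That lemma therefore applies for a large fixed $C_2$. With (2.3.1) it gives $|k'|(m^+-\delta)\le C_\kappa\mathcal H\langle\delta\rangle^2$. Time reversal gives the same bound for $|k'|(\delta-m^-)$. ∎

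The next lemma takes the place of the estimates of second derivatives in [D2] and [L4, Sections 2.2–2.4].

**Lemma 2.3.2.** *Let $d\geq1$. At points where $|\delta|\le d$,*
$$R\le C_{\kappa,d}\Big(\frac{|k''|}{\langle\sigma^+\rangle}+\frac{|k''|}{\langle\sigma^-\rangle}+\varepsilon\Big).$$

*Proof.* Here constants depend on $\kappa$ and $d$. Put $\beta=|k'|+|k''|+\varepsilon$, evaluated at $Y$, and
$$\rho=\min\big(\langle\sigma^+\rangle,\langle\sigma^-\rangle,(\beta/\varepsilon)^{1/2}\big).$$
It suffices to prove $|k''|\le C\beta/\rho$, for then $R$ is bounded both by $C|k''|/\rho$ and by $C^2\beta/\rho^2$. We may assume that $\rho$ is large.

By (B1) and (B2), $k\le0$ on a ball of radius $\rho$ at bounded distance from $Y$. Put $\lambda=\lambda^+(k''(Y))-C\varepsilon\rho$. If $\lambda>0$, then $k''(e,e)\ge\lambda$ on that ball for some unit vector $e$. Lemma 2.2.1 then gives a point at bounded distance from $Y$ where $k\le-\lambda\rho/2$. At that point $|k|\le C\beta$, because $k$ has a zero within distance $d$ of $Y$. In all cases
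$$\lambda^+(k''(Y))\le C(\beta/\rho+\varepsilon\rho)\le2C\beta/\rho.$$
Time reversal gives the same bound for $\lambda^-(k''(Y))$. ∎

### 2.4. The nearly quadratic case

Put $Q(t)=q''(t,0)$ and $\mathcal Z=\{t\in I:q(t,0)=0,\ q'(t,0)=0\}$.

**Lemma 2.4.1.** *There are $t_0\in\mathbb R$ and $c_*>0$ such that $\lambda^\pm(Q(t))\ge c_*|Q(t)|$ when $t\in\mathcal Z$ and $\pm(t-t_0)\ge0$.*

*Proof.* For $s<t$ in $\mathcal Z$, (2.1.1) shows that $Q(s)(e,e)>0$ implies $Q(t)(e,e)\ge0$.

Suppose that $Q(t_0)$ is indefinite for some $t_0\in\mathcal Z$. For $t\ge t_0$ in $\mathcal Z$, the form $Q(t)$ is then nonnegative on a fixed nonempty open cone. A nonzero form with this property has $\lambda^+>0$, and compactness gives $c_*$. The case $t\le t_0$ is symmetric.

Otherwise all these forms are semidefinite. The sets $\mathcal Z_\pm=\{t\in\mathcal Z:\pm Q(t)\ge0,\ Q(t)\neq0\}$ then satisfy $\sup\mathcal Z_-\le\inf\mathcal Z_+$. If the inequality is strict, take $t_0$ strictly between the two numbers. If not, take their common value, at which $Q=0$ by continuity. ∎

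In the next lemma it is essential that the constants do not depend on $\kappa$.

**Lemma 2.4.2.** *Given $\kappa\geq1$ and $\eta>0$, there are $r_0,\eta_1>0$ with the following property. Assume that*
$$|Q(t)|\ge\eta,\qquad|q(t,0)|+|q'(t,0)|\le\eta_1,\tag{2.4.1}$$
*and that $t>t_0$. Put $\ell=k+A^+(t)\lambda^+(Q(t))$. Then, for $|Y|\le r_0/\varepsilon$:*

(a) $\big|\ell-|k'|m^+\big|\le C|k''|\langle m^+\rangle^2$;

(b) *$\pm m^+\ge0$ implies $\pm\ell\ge-|k''|$;*

(c) *$|m^+|\le d$ implies $R\le C_d/\langle\sigma^+\rangle$.*

*The constants $C$ and $C_d$ are independent of $\kappa$ and $\eta$.*

*Proof.* We drop the superscript in $m^+,\sigma^+,r^+$ and put $\lambda=\lambda^+(Q(t))$. By Lemma 2.4.1 and compactness, $\lambda\ge c_*|Q(t)|/2$ if $\eta_1$ is small. Choose $r_1\le1$, independent of $t$, such that $|q''(t,X)-Q(t)|\le c_*\eta/(4A)$ for $|X|\le r_1$.

Put $\rho_1=r_1/\varepsilon$, $\lambda_1=\lambda(1-\frac1{2A})$ and $\lambda_2=\lambda(1+\frac1{2A})$. Then $|A^+\lambda_j-A^+\lambda|\le\lambda/2$. For some unit vector $e$, we have on $B(0,\rho_1)$
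$$k''\le\lambda_2\operatorname{Id},\qquad k''(e,e)\ge\lambda_1\ge\lambda/2,\qquad\lambda/2\le|k''|\le C\lambda.$$
Let $r_0=cr_1$, with a small fixed $c$, and put $\rho_0=r_0/\varepsilon$. We require $\eta_1\le\eta r_0^2$. Then, with $C$ independent of $c$,
$$|k|\le C\lambda\rho_0^2,\qquad|k'|\le C\lambda\rho_0\qquad\text{on }\bar B(0,3\rho_0).\tag{2.4.2}$$

*Lower bound for $\ell$.* By (2.4.2), Lemma 2.2.3 applies with $\lambda_2$ if $c$ is small. It gives $\ell\ge|k'|m-\lambda m^2-\lambda/2$, as well as (b) with the upper sign.

*Upper bound for $\ell$.* We must prove
$$\ell(Y)\le|k'|m+C\lambda\langle m\rangle^2.\tag{2.4.3}$$
For $m\ge\rho_0$ this follows from (2.4.2), since $A\le\rho_0^2$ for small $\varepsilon$. Assume $m<\rho_0$. If $m>0$, it suffices by Taylor's formula to find $Y_1$ with
$$|Y_1-Y|\le m,\qquad\ell(Y_1)\le\lambda\langle m\rangle^2.\tag{2.4.4}$$

If $r\le0$, then $m=|Y-Z|+(r^2+2A^+)^{1/2}$. By (D2), $k$ has a zero $Y_1$ at distance $|r|$ from $Z$, and it satisfies (2.4.4).

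Now let $r>0$. We claim that $r\le\rho_1/4$. Otherwise, by (B2), we could apply Lemma 2.2.1 to a ball of radius $\rho_1/4$, with $d=s=\rho_0$. This would give a point of $\bar B(0,3\rho_0)$ where $k\le-\lambda\rho_0\rho_1/16$, contradicting (2.4.2) for small $c$.

Thus $\bar B(Z,r)\subset B(0,\rho_1)$. Since $r^2=\sigma|\sigma|+2A^+$, Lemma 2.2.1 gives
$$\ell(Y_1)\le\tfrac\lambda2-\tfrac{\lambda_1}2\big(\sigma|\sigma|-|Y_1-Z|^2\big)\qquad\text{on }\bar B(Z,r).\tag{2.4.5}$$
There are three cases.

* If $\sigma<0$, then $m>0$ and $Y_1=Z$ satisfies (2.4.4).
* If $\sigma\ge0$ and $m>0$, the point of $\bar B(Z,\sigma)$ nearest to $Y$ satisfies (2.4.4).
* If $m\le0$, then $\bar B(Y,|m|)\subset\bar B(Z,\sigma)$, where $\ell\le\lambda/2$. This proves (b) with the lower sign. A step of length $|m|$ from $Y$ in the direction of $k'$ gives (2.4.3).

This proves (a) and (b).

*Proof of* (c). By (B1) and the boundedness of $R$, we may assume $\sigma\ge1$. There is a point $Y_1\in\bar B(Z,\sigma-1)$ with $|Y_1-Y|\le d+1$. By (2.4.5), (a) and Taylor's formula,
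$$\lambda\sigma/4\le\lambda/2-\ell(Y_1)\le C_d(|k'(Y)|+\lambda).$$
Since $R\le C\lambda/(|k'|+\lambda)$, (c) follows. ∎

### 2.5. Proof of Theorem 2.1.2

Given $\kappa$, Lemmas 2.2.2 and 2.3.1 allow us to choose $\theta\in(0,\frac12]$ such that, for every $m$ between $m^-$ and $m^+$,
$$\theta(m^+-m^-)\le1,\qquad\theta|k'|(m^+-m^-)\le\mathcal H_m\langle m\rangle^2.\tag{2.5.1}$$
Define
$$m_0=\begin{cases}(1-\theta)m^++\theta m^-,&t>t_0,\\ \theta m^++(1-\theta)m^-,&t\le t_0,\end{cases}\qquad\quad m=m_0+\frac{\varepsilon(T+t)}{16T}\,m_0^2 .$$
The jump of $m_0$ at $t_0$ is nonnegative. Since $|m_0|\le2/\varepsilon$, we have $|m-m_0|\le|m_0|/4$ and $\frac12\le\partial m/\partial m_0\le\frac32$. So $m$ is nondecreasing in $t$, 2-Lipschitz in $Y$, bounded by $3/\varepsilon$, and
$$\partial_tm\ge\tfrac12\partial_tm_0+\frac{\varepsilon m^2}{25T},\qquad|k'|\,|m-m_0|\le C\mathcal H_m m^2.\tag{2.5.2}$$

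Let $I_1$ be the set of times satisfying (2.4.1), with $r_0,\eta_1$ valid for Lemma 2.4.2 and for its time reversal. On $I_1$ put $g=A^+\lambda^+(Q)$ for $t>t_0$, and $g=-A^-\lambda^-(Q)$ for $t\le t_0$. Elsewhere put $g=0$.

For $t\in I_1$, Lemma 2.4.2 with (2.5.1) and (2.5.2) shows that $m$ is $L_0$-adapted to $k+g$ on $B(0,r_0/\varepsilon)$, with $L_0$ *fixed*. For $t\notin I_1$, Lemmas 2.2.2 and 2.3.1 show that $m$ is $L_1$-adapted to $k$, with $L_1$ depending on $\kappa$ but not on $\eta$. We now choose $\kappa$, $\eta$ and $U\subset B(0,r_0)$, in this order.

*Choice of $\kappa$.* Let $t\in I_1$, say $t>t_0$, and let $|m|\le D(L_0)$. Then $|m^+|\le d=2D(L_0)+1$. By Lemmas 2.2.2 and 2.4.2(c),
$$\tfrac12\partial_tm_0\ge\frac\kappa{4\langle\sigma^+\rangle}\ge\frac{\kappa R}{4C_d}.$$
We fix $\kappa\ge4C_dD(L_0)$. Then (2.1.4) holds for $t\in I_1$.

*Choice of $\eta$.* At almost all times, $\frac12\partial_tm_0\ge\frac\theta2(\langle\sigma^+\rangle^{-1}+\langle\sigma^-\rangle^{-1})$. By Lemma 2.3.2 we can fix $\eta$ so small that (2.1.4) holds with $L=L_1$ wherever $|k''|\le2\eta$. For small $U$, this covers all times with $|Q(t)|<\eta$.

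*Choice of $U$.* At the remaining times, $|q|+|q'|\ge\eta_1/2$ on $U$ if $U$ is small. Where $|m|\le D(L_1)$, (2.1.2) gives $q=O(\varepsilon)$. Hence $|k'|\ge\eta_1/(4\varepsilon)$ and $R=O(\varepsilon)$ there, and (2.1.4) follows. ∎

## 3. Energy estimates

### 3.1. Preliminaries

Put $h=\varepsilon^2$ and
$$a(t,X)=|q'(t,X)|.$$
A function of $X$ is evaluated at $X=\varepsilon Y$ when it is quantized or integrated in $Y$. Up to a unitary dilation, $s^w$ is then the semi-classical Weyl quantization of $s(t,X)$, and $k^w=h^{-1}q^w$.

The Wick quantization $s^{\rm Wick}=W^*sW$ is recalled in Appendix A.1. For $v\in L^2(\mathbb R^n)$ we write
$$V=Wv,\qquad V_s=W(s^{\rm Wick}v),\qquad\mathcal V=|V|^2*e^{-|\cdot|^2/4}.$$

**Definition 3.1.1.** Let $\mathcal O=(-T,T)\times U_0$, with $U_0$ open in $\mathbb R^{2n}$. Let $q_0(t,X)$ be complex and bounded with all its derivatives. A *model sequence* is a bounded sequence $u=u_h$ in $L^2(I\times\mathbb R^n)$, $h\to0$, with $\|\partial_tu\|$ polynomially bounded in $1/h$, which has the following properties.

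1. For all $\zeta\in C_c^\infty(\mathcal O)$, $\|\zeta^w(\partial_t-k^w-q_0^w)u\|=o(\varepsilon)$.
2. The images of the measures $|Wu|^2dt\,dY$ under $Y\mapsto\varepsilon Y$ converge weakly in $\mathcal O$ to a measure $\mu$.
3. Let $\mathcal N\subset\mathcal O$ be the largest open set such that $\|\zeta^wu\|=o(\varepsilon)$ for all $\zeta\in C_c^\infty(\mathcal N)$. Then $\mathcal N$ contains the points of $\mathcal O$ where $q\neq0$.

We put $F=\operatorname{supp}\mu$. Thus $F\cap\mathcal N=\emptyset$, and $q=0$ on $F$. A point of $\mathcal O$ is *regular* if it lies in $\mathcal N\cup\{a>0\}$. The regular points form an open set.

### 3.2. Stationary estimates

In this subsection $t$ is fixed, and the estimates are uniform in $t$. Let $U$ be a ball, $U_1$ the concentric ball of half its radius, and $c_1=1/(100T)$.

We consider $v=\omega^wu$, with $\omega\in C_c^\infty(U_1)$. All $Y$-integrals are over $U_1/\varepsilon$. By A.1, the complement contributes $O(\varepsilon^\infty)\|u\|^2$. So do the points $Z\notin U/\varepsilon$ in the kernels centered at $Y\in U_1/\varepsilon$. We omit these terms.

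**Proposition 3.2.1.** *There are a fixed constant $C_1$ and a function $D(L)$ with the following property. Let $m$ be $L$-adapted to $k+g$ on $U/\varepsilon$, and put*
$$\hat k=k+g+C_1\Delta k+c_1\varepsilon m.$$
*Then there is a positive function $\alpha$ on $U_1/\varepsilon$ such that:*

(i) *for every $c_0>0$, $\varepsilon\alpha$ has a positive lower bound, independent of $\varepsilon$, where $a\ge c_0$;*

(ii) *if $\phi(X),b(X)$ are real and bounded with all their derivatives, $0\le b\le a$, and $\tilde m=m+\varepsilon\phi$, then*
$$\begin{aligned}2\operatorname{Re}\big\langle(\hat k+\phi b)^{\rm Wick}v,\tilde m^{\rm Wick}v\big\rangle\ge{}&\tfrac12\int\alpha|V_{\tilde m}|^2-D(L)\int_{|m|\le D(L)}(R+\varepsilon)|V|^2\\&-\int\big(C\varepsilon\phi^2(a-b)+O(\varepsilon^2)\langle m\rangle^2\big)|V|^2.\end{aligned}$$
*Here $C$ is fixed, and the $O(\varepsilon^2)$ may depend on $L,\phi,b$.*

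*Proof.* Write $\mathcal H=\mathcal H_m$. Let $\theta\in(0,1)$ be a small constant, to be fixed in Step 5, and put $C_1=4/\theta^2$. Constants $C$ are independent of $\theta$ and $L$, while $C_L$ may depend on both.

*Step 1. Ellipticity for large $|m|$.* We claim that there is $D_1\ge1/\theta$, depending on $L$ and $\theta$, such that
$$|m|\ge D_1\ \Longrightarrow\ \hat km>0\quad\text{and}\quad|k'|+|k''|+C_1\varepsilon\le\theta|\hat k|.\tag{3.2.1}$$
Let $\rho^2=4(2n+1)C_1$, and suppose for instance that $m(Y)\ge L+2\rho$. Then $k+g\ge-|k''|$ on $\bar B(Y,\rho)$. With $k_*=k+g+|k''|+C\varepsilon\rho^3$, evaluated at $Y$, Taylor's formula gives
$$k_*+k'\cdot Z+\tfrac12k''(Z,Z)\ge0\qquad\text{for }|Z|\le\rho.$$
Hence $k_*\geq0$ and $\lambda^-(k'')\le2k_*/\rho^2$. Taking $|Z|=2/\theta$, we also get $|k'|+|k''|\le\frac\theta2(k_*+C_1|k''|)$. Since $\Delta k\ge|k''|-(2n+1)\lambda^-(k'')$,
$$k+g+C_1\Delta k\ge\tfrac12(k_*+C_1|k''|)-C\varepsilon\rho^3\ge\theta^{-1}(|k'|+|k''|)-C\varepsilon\rho^3.$$
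Adding $c_1\varepsilon m$ gives (3.2.1) for large $D_1$.

*Step 2. The function $\alpha$.* Put
$$\alpha=\hat k/m\quad\text{if }|m|\ge D_1,\qquad\quad\alpha=|k'|+\mathcal H\quad\text{if }|m|<D_1.$$
By (2.1.2), $|\hat k-|k'|m|\le C_L\mathcal H\langle m\rangle^2$. With (3.2.1) and $\mathcal H\le C$, this gives successively
$$\big|\alpha-|k'|\big|\le C_L\mathcal H\langle m\rangle,\qquad|k'|+\varepsilon\le\alpha\langle m\rangle,\qquad(\alpha-|k'|)^2\le C_L\alpha\langle m\rangle^2.\tag{3.2.2}$$

To prove (i), let $|k'|\ge c_0/\varepsilon$. If $|m|\le c/\varepsilon$ with $c$ small, use the first inequality in (3.2.2). If, say, $m>c/\varepsilon$, then $k+g\ge-C$ on $B(Y,c/(4\varepsilon))$. A step of length $c'/\varepsilon$, with $c'$ small, in the direction of $-k'$ shows that $\hat k\ge c''/\varepsilon^2$. Hence $\alpha\ge c''/(3\varepsilon)$.

*Step 3. Comparison of $\hat k$ and $\alpha m$.* Define
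$$e(Y)=\frac1{\alpha(Y)}\sup_{Z\in U/\varepsilon}\frac{|\hat k(Z)-\alpha(Y)m(Z)|^2}{\langle Z-Y\rangle^6}.$$
Taylor's formula gives
$$\mathcal H(Z)\le C\mathcal H(Y)\langle Z-Y\rangle,\qquad|k'(Z)-k'(Y)|\le C\mathcal H(Y)\langle Z-Y\rangle^2,$$
$$|\hat k(Z)-\hat k(Y)|\le C\big(|k'|+|k''|+C_1\varepsilon\big)(Y)\,\langle Z-Y\rangle^3.$$
The first two bounds, with Step 2, imply $e\le C_L\mathcal H^2\langle m\rangle^4/\alpha$ everywhere. The third, with (3.2.1), implies $e\le C\theta^2\alpha m^2$ where $|m|\ge D_1$.

With the constant $C_L$ just obtained, put
$$\alpha_0=\frac{|\hat k|+|k'|+|k''|+C_1\varepsilon}{\langle m\rangle},\qquad w=\min\Big(\alpha_0,\ \frac{C_L\mathcal H^2\langle m\rangle^2}{\theta^2\alpha_0}\Big).$$
Taylor's formula also gives $\alpha_0(Z)\le C\alpha_0(Y)\langle Z-Y\rangle^4$ for all $Y,Z$. Therefore
$$w(Z)\le Cw(Y)\langle Z-Y\rangle^8,\tag{3.2.3}$$
with $C$ independent of $\theta$ and $L$.

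Where $|m|\ge D_1$, we have $\alpha/2\le\alpha_0\le2\alpha$. Where $|m|<D_1$, the functions $\alpha$ and $\alpha_0$ are comparable with constants $C_L$, and $\mathcal H\le\alpha$. It follows that, everywhere,
$$e\le\big(C\theta^2\langle m\rangle^2+C_L\big)w.\tag{3.2.4}$$

*Step 4. Comparison of $\phi b$ and $\alpha\varepsilon\phi$.* Define $e_1(Y)$ like $e(Y)$, with $\phi(\varepsilon Z)\big(b(\varepsilon Z)-\varepsilon\alpha(Y)\big)$ in place of $\hat k(Z)-\alpha(Y)m(Z)$. Since $b\ge0$, we have $|b'|=O(\sqrt b)$. Since $a=\varepsilon|k'|$,
$$|b(\varepsilon Z)-\varepsilon\alpha(Y)|\le(a-b)+\varepsilon\big|\alpha-|k'|\big|+O(\varepsilon\sqrt b+\varepsilon^2)\langle Z-Y\rangle^2,$$
where the functions on the right are evaluated at $Y$. Separating the cases $|k'|\le2\alpha$ and $|k'|>2\alpha$, we find
$$(a-b)^2/\alpha\le2\varepsilon(a-b)+4\varepsilon^2(\alpha-|k'|)^2/\alpha.$$
Using (3.2.2) and $b\le\varepsilon|k'|$, we conclude that
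$$e_1\le C\varepsilon\phi^2(a-b)+O(\varepsilon^2)\langle m\rangle^2.\tag{3.2.5}$$

*Step 5. Conclusion.* The scalar product in (ii) equals $\int V_{\hat k+\phi b}\overline{V_{\tilde m}}$. By (A.1.1), at each point,
$$|V_{\hat k+\phi b}-\alpha V_{\tilde m}|^2\le C\alpha(e+e_1)\mathcal V,\qquad|V_{\tilde m}-mV|^2\le C\mathcal V.$$
The first inequality gives
$$2\operatorname{Re}V_{\hat k+\phi b}\overline{V_{\tilde m}}\ge\alpha|V_{\tilde m}|^2-C(e+e_1)\mathcal V.$$
Since $w\le2\alpha$ where $|m|\ge D_1$, the second gives, everywhere,
$$\tfrac12\alpha|V_{\tilde m}|^2\ge\tfrac18w(m^2-D_1^2)|V|^2-Cw\mathcal V.$$
By (3.2.3) and (3.2.4),
$$C\int(e+w)\mathcal V\le\int(C'\theta^2m^2+C_L)\,w|V|^2.$$
We fix $\theta$ so that $C'\theta^2\le1/16$. The terms containing $e$ and $w$ then add up to at least $\int w(m^2/16-C_L)|V|^2$. This integrand is negative only where $|m|\le4\sqrt{C_L}$. There $w\le C'_L(R+\varepsilon)$, by the definitions of $w$ and $\mathcal H$.

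Finally, $\int e_1\mathcal V$ is estimated by (3.2.5), because $\phi^2(a-b)$ has Lipschitz constant $O(\varepsilon)$ in $Y$. ∎

### 3.3. The multiplier method

**Theorem 3.3.1.** *Let $u$ be a model sequence and $X_0\in U_0$. There are a ball $U_1$ centered at $X_0$, a constant $C_0$, and a measure $\tilde\mu$ with positive continuous density with respect to $\mu$, such that the following holds.*

*Let $\psi,\phi,b$ be smooth real functions of $(t,X)$, with $0\le b\le a$. Let $0\le\chi\in C_c^\infty((-T,T)\times U_1)$. Assume that $\partial_t\psi=\phi b$ near $\operatorname{supp}\chi$, and that all points of $\operatorname{supp}\partial_t\chi$ are regular. Then*
$$\int\chi^2e^{2\psi}\Big[\partial_t\phi+\frac{\psi''(H_q,H_q)}a-C_0\big(1+|q''||\psi'|+\phi^2(a-b)\big)\Big]d\tilde\mu\ \le\ C_\chi\int_{\operatorname{supp}d\chi}e^{2\psi}d\tilde\mu.\tag{3.3.1}$$
*The quotient is $0$ where $a=0$. The constant $C_\chi$ is independent of $\psi,\phi,b$.*

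*Proof.* We may assume that $X_0=0$ and that $\psi,\phi,b$ have compact support. Take $C_1$ and $D$ from Proposition 3.2.1. Then take $U\subset U_0$, $g$ and $m$ from Theorem 2.1.2. The $O$ and $o$ terms below may depend on $\chi,\psi,\phi,b$.

*Step 1. Conjugation.* For a symbol $\omega(t,X)$, the Weyl calculus gives
$$(\partial_t-k^w)\omega^w=\omega^w(\partial_t-k^w)+(\partial_t\omega+iH_q\omega)^w+O(\varepsilon^2).\tag{3.3.2}$$
Put $\psi_0=\int_0^t\big(g+(C_1+\frac14)\Delta q-\operatorname{Re}q_0\big)ds$ and replace $u$ by $(e^{\psi_0})^wu$. This replaces $\mu$ by $\tilde\mu=e^{2\psi_0}\mu$ and preserves $\mathcal N$. It replaces $q_0$ by $g+(C_1+\frac14)\Delta q+iq_1$, with $q_1$ real.

Now let $\omega=\chi e^\psi$, $v=\omega^wu$ and $f=H_q\omega$. Choose a cutoff $0\le\zeta\le1$, supported in $\{a>0\}$, such that $(1-\zeta)\partial_t\chi$ is supported in $\mathcal N$. Put $s=\zeta e^\psi\partial_t\chi$. By (3.3.2) and (A.1.2), we have in $L^2$
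$$\partial_tv=(\hat k+\phi b)^{\rm Wick}v-c_1\varepsilon m^{\rm Wick}v+iq_1^wv+s^wu+if^wu+o(\varepsilon).\tag{3.3.3}$$

*Step 2. The energy inequality.* Put $M=\tilde m^{\rm Wick}$. Since $m$ is nondecreasing in $t$, an integration by parts gives
$$0\ge\iint(\partial_tm+\varepsilon\partial_t\phi)|V|^2+2\operatorname{Re}\langle\partial_tv,Mv\rangle.$$
We insert (3.3.3). Its first term is handled by Proposition 3.2.1, and (2.1.4) absorbs the error containing $R$. The next three terms contribute at least, respectively,
$$-2c_1\varepsilon\iint\big(m^2+o(1)\langle m\rangle^2\big)|V|^2,\qquad-C_0\varepsilon\|v\|^2-o(\varepsilon),\qquad-\tfrac12\iint\alpha|V_{\tilde m}|^2-C_\chi\varepsilon\|s^wu\|^2-o(\varepsilon).$$
For the second bound we used (A.1.3), and for the third, Proposition 3.2.1(i). The remainder in (3.3.3) contributes $o(\varepsilon)(1+\iint\langle m\rangle^2|V|^2)$.

The term $if^wu$ gives the quadratic form, evaluated on $u$, of the operator
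$$i(\omega^wMf^w-f^wM\omega^w)=\omega^wi[M,f^w]-f^wi[M,\omega^w]+i[\omega^w,f^w]M.$$
By A.1, this operator is $\varepsilon\mathcal F^{\rm Wick}+O(\varepsilon^2)$, where
$$\mathcal F=\omega H_mf-fH_m\omega+\varepsilon m\,H_\omega f$$
is bounded uniformly in $\varepsilon$. Dividing by $\varepsilon$, we obtain
$$\iint\Big[\frac{m^2}{50T}-o(1)\langle m\rangle^2+\partial_t\phi-C_0-C_0\phi^2(a-b)\Big]|V|^2+\iint\mathcal F|Wu|^2\le C_\chi\|s^wu\|^2+o(1).\tag{3.3.4}$$
In particular $\iint m^2|V|^2$ is bounded. Since $V=\omega Wu+O(\varepsilon)$ in $L^2$ and $|m|\le3/\varepsilon$,
$$\iint\langle m\rangle^2\omega^2|Wu|^2=O(1).\tag{3.3.5}$$

*Step 3. Passage to the limit.* Since $\omega\ge0$, we have $|\omega'|^2=O(\omega)$. The last term of $\mathcal F$ is thus $O((\varepsilon|m|\omega)^{1/2})$, and its integral tends to $0$ by (3.3.5). The other two terms add up to at least $\mathcal B(H_m,H_q)-2|q''|\omega|\omega'|$, where
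$$\mathcal B=\omega\omega''-\omega'\otimes\omega'=\omega^2\psi''+e^{2\psi}(\chi\chi''-\chi'\otimes\chi').$$
We claim that
$$\iint\mathcal B(H_m,H_q)|Wu|^2\longrightarrow\int a^{-1}\mathcal B(H_q,H_q)\,d\tilde\mu.\tag{3.3.6}$$
Both integrands are $O(\omega a)$. So it suffices to prove this after multiplying $\mathcal B$ by a smooth cutoff with compact support in $\{\omega>0,\ a>0\}$.

On that support, (2.1.2) gives $m-k/|k'|=O(\varepsilon)\langle m\rangle^2$. Integrate by parts in $Y$, using the bound for $\nabla|Wu|^2$ in (A.1.1) and then (3.3.5). This shows that replacing $m$ by $k/|k'|$ changes the integral by $O(\varepsilon)$. The gradient of $k/|k'|$ is $(q/a)'(\varepsilon Y)$, and the continuous function $(q/a)'$ equals $q'/a$ on $F$. This proves (3.3.6).

Letting $h\to0$ in (3.3.4) now gives (3.3.1). ∎

## 4. From semi-classical to semi-global estimates

### 4.1. Two maximum principles

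In 4.1 and 4.2 we consider a model sequence. The field $H_q$ acts in $X$ only.

**Lemma 4.1.1.** *In the open set $\{a>0\}$, the set $F$ is invariant under the flows of $\partial_t$ and $H_q$.*

*Proof.* Consider an exterior normal to $F$ at a point $y$ where $a>0$. Up to sign it is $d\Phi(y)$, for a smooth $\Phi$ whose restriction to $F$ has a strict local maximum at $y$. By Bony's theorem, it suffices to show that $\partial_t\Phi=H_q\Phi=0$ at $y$.

Suppose this fails. Near $y$ take $b=a$, $\psi=Ne^{\Lambda\Phi}$ and $\phi=\partial_t\psi/a$. The bracket in (3.3.1) is at least
$$N\Lambda e^{\Lambda\Phi}\Big(\Lambda\frac{(\partial_t\Phi)^2+(H_q\Phi)^2}a-C\Big)-C_0,$$
with $C$ independent of $N$ and $\Lambda$. Fix a large $\Lambda$, and a cutoff $\chi$ with small support, equal to $1$ near $y$. Then the bracket exceeds $1$ on $\operatorname{supp}\chi$ for large $N$. Since $\Phi<\Phi(y)$ on the compact set $F\cap\operatorname{supp}d\chi$, (3.3.1) fails as $N\to\infty$. ∎

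**Lemma 4.1.2.** *Let $U_1$ and $C_0$ be as in Theorem 3.3.1. Let $\mathcal C=[t_1,t_2]\times\bar B\subset(-T,T)\times U_1$ be a cylinder whose two end faces consist of regular points. Let $\Phi_0(X)$ and $\beta(t,X)>0$ be smooth, and put*
$$\Phi=\Phi_0+\int_{t_1}^t\beta a\,ds,\qquad G=|\Phi_0'|+\int_{t_1}^t\big(|\beta'|a+\beta|q''|\big)ds.$$
*If $\partial_t\beta>C_0|q''|G$ on $F\cap\mathcal C\cap\{a=0\}$, then*
$$\sup_{F\cap\mathcal C}\Phi=\sup_{F\cap\partial\mathcal C}\Phi.$$

*Proof.* Let $b=(a^2+N^{-4})^{1/2}-N^{-2}$. This is a smooth, convex, 1-Lipschitz function of $q'$. Hence $|b'|\le|q''|$ and $b''\ge-C\operatorname{Id}$, uniformly in $N$. Also $b\geq0$ and $0\le a-b\le N^{-2}$.

Define $\Phi_N$ like $\Phi$, with $b$ in place of $a$. On $\mathcal C$ we have $\Phi_N\to\Phi$ uniformly, $|\Phi_N'|\le G$, and $\Phi_N''\ge-C'\operatorname{Id}$ with $C'$ independent of $N$. Take
$$\psi=Ne^{\Lambda\Phi_N},\qquad\phi=N\Lambda\beta e^{\Lambda\Phi_N}.$$
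Then $\partial_t\psi=\phi b$, and the bracket in (3.3.1) is at least
$$N\Lambda e^{\Lambda\Phi_N}\big[\partial_t\beta-C_0|q''|G+(\Lambda\beta^2-C')a\big]-C_\Lambda.$$
By the hypothesis and compactness, we can fix $\Lambda$ so that this exceeds $1$ on $F\cap\mathcal C$ for large $N$.

Take $\chi=\chi_1(t)\chi_2(X)$, supported in the interior of $\mathcal C$ and equal to $1$ outside a thin collar of $\partial\mathcal C$. Then $\operatorname{supp}\partial_t\chi$ consists of regular points. Letting $N\to\infty$ in (3.3.1) shows that the supremum of $\Phi$ on $F\cap\mathcal C$ is attained in the closed collar. Finally, let the collar shrink to $\partial\mathcal C$. ∎

### 4.2. Propagation along lines

A *line* is a set $(-T,T)\times\{X\}$ with $X\in U_0$. We first show that the Hessian, which appears in the hypothesis of Lemma 4.1.2, vanishes at the relevant points of $F$.

**Lemma 4.2.1.** *Let $(t_*,X_0)\in F$, with $a(t_*,X_0)=0$. If the line through this point has regular points on both sides of it, then $q''(t_*,X_0)=0$.*

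*Proof.* Take $X_0=0$, and suppose that the Hessian is not zero. After a time reversal if necessary, it is positive on an open cone. Choose a basis $(e_j)$ in that cone.

By (2.1.1) there is $s_0>0$ such that $q(t,se_j)\ge0$ for $t\ge t_*$ and $|s|\le s_0$. Hence $|s|\,|q'(t,0)\cdot e_j|\le q(t,0)+Cs^2$, and therefore
$$a(t,0)^2\le Cq(t,0)\qquad\text{for }t\ge t_*.$$
We can thus fix $C_*$ so large that $a(t,0)=C_*r>0$ implies $a(t,X)>0$ for $|X|\le r$, and also $q(t,X)>0$ there if $t\ge t_*$.

*The cylinder.* Let $[t_-,t_+]$ be the largest interval containing $t_*$ on which $a(t,0)=0$, and let $r$ be small.

If $(t,0)\in\mathcal N$ for some $t\in(t_*,t_+]$, fix such a time as $t_2$. Otherwise $t_+<T$, and $a(t,0)>0$ at times arbitrarily close to $t_+$ on the right. Then let $t_2$ be the first time after $t_+$ at which $a(t,0)=C_*r$. It tends to $t_+$ as $r\to0$. Define $t_1<t_*$ in the same way.

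For small $r$, the cylinder $\mathcal C=[t_1,t_2]\times\bar B(0,r)$ has these properties:

* its right face lies in $\mathcal N$;
* its left face lies in $\mathcal N$ or in $\{a>0\}$;
* $\int_{t_1}^{t_2}a(t,0)\,dt=o(r)$ as $r\to0$.

*The weight.* For $\theta\in(0,1)$ and $\Lambda_1\geq1$, put
$$\rho=(\theta^2r^2+|X|^2)^{1/2},\qquad\Phi_0=-\log\rho,\qquad\beta=e^{\Lambda_1(t-t_1)}/\rho.$$
If $r$ is small, depending on $\theta$, then $\int_{t_1}^{t_2}a(t,X)\,dt\le C\rho$. Hence
$$G\le C\beta,\qquad\Phi\le-\log\rho+Ce^{2T\Lambda_1},$$
with $C$ independent of $\Lambda_1,\theta,r$. Fix $\Lambda_1$ so large that Lemma 4.1.2 applies. Then fix $\theta$ so small that $\Phi<-\log(\theta r)$ when $|X|=r$. Finally take $r$ small.

We have $\Phi(t_*,0)\ge-\log(\theta r)$, with strict inequality if the left face lies in $\{a>0\}$. On that face $\Phi\le-\log(\theta r)$. Since $F$ does not meet $\mathcal N$, the value $\Phi(t_*,0)$ exceeds the supremum of $\Phi$ on $F\cap\partial\mathcal C$. This contradicts Lemma 4.1.2. ∎

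Call a point *good* if it is regular and not in $F$. The good points form an open set containing $\mathcal N$.

**Proposition 4.2.2.** *If a segment of a line has one good end point and one regular end point, then its interior does not meet $F$.*

*Proof.* By translation and time reversal, we may take the segment $[t_1,t_2]\times\{0\}$, with $(t_2,0)$ good. Choose a thin cylinder around it whose right face is good and whose left face lies in $\mathcal N$ or in $\{a>0\}$.

By Lemma 4.2.1, $q''=0$ at the points of $F$ in this cylinder where $a=0$. So Lemma 4.1.2 applies with $\beta=e^t$ and $\Phi_0=-C|X|^2$, for any $C$. For large $C$, we have $\Phi<0$ on the lateral boundary and $\Phi\le0$ on the left face. For $t>t_1$ we have $\Phi(t,0)\ge0$, strictly if $a(t_1,0)>0$. Hence $(t,0)\notin F$. ∎

Two consequences will be used.

* (P1) A line which meets $F\cap\{a>0\}$ contains no good point.
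* (P2) $\partial_tq=0$ on $F$. Indeed, if $q=0$ and $\partial_tq\ne0$ at a point, then the nearby points of its line belong to $\mathcal N$.

### 4.3. Propagation along semi-bicharacteristics

Let $\mathcal U\subset T^*\mathcal M\setminus0$ be open, lying over a set where (Ψ) holds. Let $u_h$ be a sequence of distributions supported in a fixed compact set and polynomially bounded in some Sobolev norm. Assume that, microlocally in $\mathcal U$ and in $L^2$ norm,
$$u_h=O(1),\qquad h^mP^*u_h=o(h^{3/2}).\tag{4.3.1}$$
Assume also that $u_h$ has a semi-classical defect measure in $\mathcal U$, and let $F$ be its support.

Let $\mathcal N_0\subset\mathcal U$ be the open set where $u_h=o(h^{1/2})$ microlocally. It contains all non-characteristic points and does not meet $F$.

**Theorem 4.3.1.** *A compact semi-bicharacteristic interval in $\mathcal U$ with both end points in $\mathcal N_0$ does not meet $F$.*

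*Proof.* Let $\Sigma_1$ be the set of characteristic points where $d\operatorname{Re}p$ and $d\operatorname{Im}p$ are linearly dependent, and put $F_2=F\setminus\Sigma_1$.

We use the charts of Proposition A.2.1. In such a chart, $\bar p$ is an elliptic multiple of $\tau+iq(t,X)$. We identify $\{\tau=0\}$ with $\mathcal O$. Then $F$ is the set attached to a model sequence, and $\mathcal N_0\cap\{\tau=0\}\subset\mathcal N$. Moreover $\Sigma_1=\{\tau=q=\partial_tq=a=0\}$, and $F_2=F\cap\{a>0\}$ by (P2).

We begin with an observation. Let $S$ be a closed subset of $\{\tau=q=\partial_tq=0\}$ which contains, through each of its points, a short two-sided integral curve of $\partial_t$ and one of $H_q$. On $S$, the field $H_{\operatorname{Re}zp}$ is a linear combination of these two fields. It is therefore orthogonal to the exterior normals of $S$. By Bony's theorem, a semi-bicharacteristic meeting $S$ stays in $S$ as long as it stays in the chart.

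In particular, by Lemma 4.1.1, a nonconstant semi-bicharacteristic through a point of $F_2$ stays in $F_2$ near that point.

*Step 1. No semi-bicharacteristic $\gamma$ in $\mathcal U$ joins $F_2$ to $\mathcal N_0$.* Changing $z$ to $-z$ reverses the orientation. So suppose that $\gamma(0)\in F_2$ and that $\gamma$ enters $\mathcal N_0$ later. Put
$$s_*=\inf\{s\geq0:\gamma(s)\in\mathcal N_0\},\qquad s_1=\sup\{s\in[0,s_*]:\gamma(s)\in F_2\}.$$
Then $\gamma(s_1)\in F$. By the observation, $\gamma(s_1)\notin F_2$, so $\gamma(s_1)\in\Sigma_1$.

Let $s_2\le s_*$ be maximal such that $\gamma([s_1,s_2])\subset\Sigma_1$. This arc is embedded, or is a point: otherwise $\gamma$ would be periodic and would never enter $\mathcal N_0$. Take a chart around it. Let $S$ be the closure in $\mathcal O$ of the union of the lines which meet $F_2$.

The set $S$ is a union of lines, and by (P1) it contains no good point. Hence $S\cap\mathcal N=\emptyset$ and $q=\partial_tq=0$ on $S$. A point of $S$ lies in $F_2$ if $a>0$, and in $\Sigma_1$ if $a=0$. The integral curve of $H_q$ through such a point stays locally in $F_2\subset S$ in the first case, and is constant in the second. So the observation applies to $S$.

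The curve $\gamma$ meets $F_2\subset S$ at parameters arbitrarily close to $s_1$. It therefore stays in $S$ up to some parameter larger than $s_2$. Thus $s_2<s_*$. The points $\gamma(s)$ with $s$ slightly larger than $s_2$ are not in $F_2$, by the definition of $s_1$. So they lie in $\Sigma_1$, which contradicts the definition of $s_2$.

*Step 2. Conclusion.* Let $\gamma$ be as in the theorem. Every characteristic point near $\gamma$ lies on a nearby integral curve of the same field $H_{\operatorname{Re}zp}$, and this curve reaches $\mathcal N_0$. By Step 1, a neighborhood of $\gamma$ is disjoint from $F_2$.

Suppose that $y\in\gamma\cap F$. Then $y\in\Sigma_1\setminus\mathcal N_0$. Let $\gamma_0$ be the maximal subarc of $\gamma$ through $y$ contained in $\Sigma_1\setminus\mathcal N_0$. It is compact, it is embedded or a point, and $\gamma$ extends beyond it on both sides. Take a small chart around $\gamma_0$. In this chart all regular points are good.

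If one of the two half-lines issuing from $y$ had no regular point, it would lie in $\Sigma_1\setminus\mathcal N_0$. The nonvanishing field $H_{\operatorname{Re}zp}$ would be tangent to it, so $\gamma$ would follow it beyond $\gamma_0$. This contradicts maximality.

So there are good points on the line on both sides of $y$, and Proposition 4.2.2 gives $y\notin F$. ∎

### 4.4. Proof of Theorem 1.2.2

*Proof of* (i). After cutting off $P$ outside a large compact set, we may assume that $\mathcal M$ is compact. Let $\operatorname{Id}=\sum_{j\ge0}E_j$ be a Littlewood–Paley decomposition for a Laplace operator on $\mathcal M$. Put $\sigma=s+m-\frac32$ and, for $v\in\mathcal E'(K)$,
$$x_j=2^{j\sigma}\|E_jv\|,\qquad y_j=2^{js}\|E_jP^*v\|.$$
For $N\ge1$ we use the frequency envelopes (compare [T])
$$x_j^*=\sup_l2^{-N|l-j|}x_l,\qquad y_j^*=\sup_l2^{-N|l-j|}y_l.$$
We claim that there is $C$, independent of $v$, such that
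$$x_j\le Cy_j^*+\tfrac12x_j^*\qquad\text{for }j\ge C.\tag{4.4.1}$$

If not, there are a sequence of distributions $v$ and indices $j\to\infty$ with $x_j=1$, $x_j^*\le2$ and $y_j^*\to0$. Put $h=2^{-j}$ and $u_h=h^{-\sigma}v$. Then
$$\|E_lu_h\|\le2\cdot2^{(N+|\sigma|)|l-j|},\qquad\|E_lh^mP^*u_h\|\le h^{3/2}y_j^*\,2^{(N+|s|)|l-j|}.$$
So $u_h$ is polynomially bounded in a Sobolev norm and satisfies (4.3.1) in all of $T^*\mathcal M\setminus0$. Pass to a subsequence which has a defect measure.

The set $\mathcal N_0$ contains the non-characteristic points and the points not lying over $K$. Every other point lies on a semi-bicharacteristic interval with end points of these two kinds, because $K$ is non-trapping. By shortening the interval, we may assume that it lies over the set where (Ψ) holds. Theorem 4.3.1 shows that the defect measure vanishes on $T^*\mathcal M\setminus0$. This contradicts $\|E_ju_h\|=1$ and proves (4.4.1).

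Now let $v\in\mathcal E'(K)\cap H^{-M}$, with $P^*v\in H^s$. Choose $N\ge\max(1,M+\sigma)$, so that $x_j^*$ is finite. For all $j\geq0$,
$$x_j\le Cy_j^*+\tfrac12x_j^*+C'2^{-Nj}\|v\|_{-M}.$$
Each sequence on the right is its own envelope. Taking envelopes and absorbing $\frac12x_j^*$, we get
$$x_j^*\le2Cy_j^*+2C'2^{-Nj}\|v\|_{-M}.$$
Since $\|y^*\|_{\ell^2}\le3\|y\|_{\ell^2}$, this proves that $v\in H^\sigma$, with the estimate (1.2.1). It follows that $N(K)\subset C^\infty$, and Rellich's theorem shows that $N(K)$ is finite dimensional.

*Proof of* (ii). We return to the original manifold and follow the duality argument of [H2, Theorem 26.1.7].

By homogeneity, compactness and the continuous dependence of integral curves, every sufficiently small compact neighborhood $K'$ of $K$ is non-trapping. The finite dimensional spaces $N(K')$ decrease to $N(K)$ as $K'$ shrinks to $K$. We can therefore fix $K'$ with $N(K')=N(K)$.

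By (1.2.1) for $K'$ and Rellich's theorem, for every $s$,
$$\|v\|_{-s}\le C_s\|P^*v\|_{3/2-m-s}\qquad\text{if }v\in\mathcal E'(K'),\quad v\perp N(K).\tag{4.4.2}$$
Let $f\in H^s_{\rm loc}$ be orthogonal to $N(K)$. Then $|\langle f,v\rangle|\le C\|P^*v\|_{3/2-m-s}$ for all smooth $v$ supported in $K'$. The Hahn–Banach theorem gives $u\in H_{\rm loc}^{s+m-3/2}$ with $Pu=f$ in the interior $V$ of $K'$.

Finally, let $C^\infty(K')$ be the quotient of $C^\infty(\mathcal M)$ by the functions which are flat on $K'$. Its dual is $\mathcal E'(K')$. By (4.4.2) and weak compactness, $P^*\mathcal E'(K')$ meets every closed ball of every Sobolev space in a weakly closed set. By Banach's theorem it is weakly closed in $\mathcal E'(\mathcal M)$. Hence $P:C^\infty(\mathcal M)\to C^\infty(K')$ has closed range, equal to the orthogonal of $N(K)$. This gives smooth solutions for smooth $f$. ∎

## A. Appendix

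### A.1. The Wick quantization

Let $\varphi_Y$ be the normalized Gaussian coherent state centered at $Y\in\mathbb R^{2n}$, and put $Wv(Y)=(2\pi)^{-n/2}\langle v,\varphi_Y\rangle$. The following facts are standard; see [L3] and [L4, Appendix A.1], where the normalization is different.

The map $W$ is an isometry. The kernel of $\Pi=WW^*$ has modulus $(2\pi)^{-n}e^{-|Y-Z|^2/4}$. The Weyl symbol of $s^{\rm Wick}=W^*sW$ is $s*\pi^{-n}e^{-|\cdot|^2}$.

We have $V_s=\Pi(sV)$ and $V_1=V$. Also $\nabla|V|^2(Y)=\operatorname{Re}(V_s\overline V)(Y)$ for $s(Z)=2(Z-Y)$. The Cauchy–Schwarz inequality therefore gives
$$|V_s(Y)|^2\le C\,\mathcal V(Y)\sup_Z\frac{|s(Z)|^2}{\langle Z-Y\rangle^6},\qquad\big|\nabla|V|^2\big|\le C\mathcal V.\tag{A.1.1}$$

Let $s(X)$ be bounded with all its derivatives, and evaluated at $X=\varepsilon Y$. Taylor's formula, the Calderón–Vaillancourt theorem and Schur's test give, in operator norm,
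$$s^w=s^{\rm Wick}+O(\varepsilon^2),\qquad k^{\rm Wick}=(k+\tfrac14\Delta k)^w+O(\varepsilon^2),\qquad Ws^w=sW+O(\varepsilon).\tag{A.1.2}$$
By the semi-classical calculus, $Ws^wu$ is $O(\varepsilon^\infty)\|u\|$ in $L^2$ on any set where $\varepsilon Y$ stays at a fixed positive distance from $\operatorname{supp}s$.

Finally, let $m(Y)$ be 2-Lipschitz, and write $H_ms=s'(\varepsilon Y)\cdot H_m(Y)$. All derivatives of positive order of the Weyl symbol of $m^{\rm Wick}$ are bounded, and $s'(\varepsilon Y)$ has derivatives $O(\varepsilon)$. The Weyl calculus then gives
$$i[m^{\rm Wick},s^w]=\varepsilon(H_ms)^{\rm Wick}+O(\varepsilon^2).\tag{A.1.3}$$

### A.2. Reduction to a model sequence

This is a semi-classical version of the reduction in [H2, Proposition 26.4.13]. We use the setting of 4.3.

**Proposition A.2.1.** *Consider a nonconstant semi-bicharacteristic in $\mathcal U$. Let $\gamma_0$ be a characteristic point on it, or a compact embedded subarc contained in $\Sigma_1$.*

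*There are symplectic coordinates $(t,\tau,X)$ near $\gamma_0$ in which $\gamma_0$ is a segment of the $t$-axis and $e\bar p=\tau+iq(t,X)$. Here $e\ne0$, and $q$ is real and satisfies (2.1.1).*

*Moreover, there is a model sequence on a set $\mathcal O=(-T,T)\times U_0$ containing $\gamma_0$ with the following property. When $\mathcal O$ is identified with $\{\tau=0\}$, its set $F$ coincides with that of $u_h$, and its set $\mathcal N$ contains $\mathcal N_0\cap\{\tau=0\}$.*

*Proof.* By Darboux's theorem, extended along the flow, we may first take $\tau=\operatorname{Re}zp$, with $\gamma_0$ on the $t$-axis. Then $\bar p=0$ and $\partial_\tau\bar p\ne0$ on $\gamma_0$.

By the Malgrange division theorem and a partition of unity in $t$, every smooth function near $\gamma_0$ is the sum of a multiple of $\bar p$ and a function of $(t,X)$. In particular $\tau=e\bar p+s_0(t,X)$. On $\gamma_0$ we have $s_0=0$ and $e\,\partial_\tau\bar p=1$.

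If $\gamma_0\subset\Sigma_1$, then $d\bar p$ is proportional to $d\tau$ on $\gamma_0$, so $ds_0=0$ there. In either case, the time-dependent Hamilton flow of $-\operatorname{Re}s_0$ gives new symplectic coordinates which preserve $t$ and $\gamma_0$, and in which $\tau-\operatorname{Re}s_0$ is the new $\tau$. Thus $e\bar p=\tau+iq(t,X)$.

Condition (Ψ), with the factor $\bar e$, says that $-q$ does not change sign from $-$ to $+$ as $t$ increases. This is (2.1.1). We translate $t$ so that the interval is symmetric, and extend $q$ by means of a nonnegative cutoff in $X$.

The coordinate neighborhood may be taken contractible. The change of coordinates is then quantized by an elliptic semi-classical Fourier integral operator. Let $\tilde u_h$ be the image of $u_h$ under this operator. After multiplication by $e^w$, the conjugate of $h^mP^*$ has symbol $\tau+iq+hs_1+O(h^2)$. Write $s_1=e_1(\tau+iq)+iq_0(t,X)$, and multiply on the left by $1-he_1^w$. Near $\gamma_0$ we obtain, microlocally,
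$$(hD_t+iq^w+ihq_0^w)\tilde u_h=-ih(\partial_t-k^w-q_0^w)\tilde u_h=o(h^{3/2}).$$

Finally, take $u=\chi^w\tilde u_h$, where $\chi(t,\tau,X)$ has compact support in the chart and equals $1$ near $\overline{\mathcal O}\times\{\tau=0\}$. Over $\mathcal O$, the commutator with $\chi^w$ is microsupported where $\tau\neq0$. At those points, and at those where $q\ne0$, ellipticity gives $\tilde u_h=o(h^{3/2})$. Hence $u$ is a model sequence with the stated properties. ∎
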